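\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\defn#1{{\bfseries\itshape #1}}
\def\d{\mathrm{d}}
\def\D{\mathrm{D}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\SO{\mathbf{SO}}
\def\xx{\mathbf{x}}
\def\yy{\mathbf{y}}
\def\nn{\mathbf{n}}
\def\uu{\mathbf{u}}
\def\ee{\mathbf{e}}
\def\oo{\mathbf{o}}
\def\pp{\mathbf{p}}
\def\EE{\mathbf{E}}
\def\FF{\mathbf{F}}
\def\JJ{\mathbf{J}}
\def\LL{\mathbf{L}}
\def\bxi{\boldsymbol{\xi}}
\def\Ck{\cos_\kappa}
\def\Sk{\sin_\kappa}
\def\wh{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Non-collision singularities of the $N$-body problem on a sphere}
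\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the gravitational $N$-body problem on a sphere has non-collision singularities for every $N\geq3$, for an open set of masses and on every energy level. This answers, for positive curvature, a question of Diacu, P\'erez-Chavela and Santoprete, and shows that the theorems of Painlev\'e and von Zeipel both fail on the sphere. For three bodies, the singular solutions have full Hausdorff dimension among those of given energy and zero angular momentum. In these solutions a light body encounters a tight binary infinitely often, alternately attracting it and, from the antipodal point, repelling it. We analyse each encounter by treating the curvature, measured on the scale of the encounter, as a small parameter.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

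The subject of this paper is the way in which a solution of the gravitational $N$-body problem on a sphere can cease to exist. The bodies interact through the cotangent potential, the usual analogue of Newton's potential in positive curvature; background and history can be found in \cite{DPS,D}. A solution has a \defn{singularity} at a finite time $t^*$ if its maximal interval of existence ends there. Following Painlev\'e, one speaks of a \defn{non-collision singularity}, or pseudocollision, if the configuration has no limit as $t\to t^*$.

In Euclidean space, Painlev\'e \cite{P} proved that three bodies cannot have such a singularity and conjectured that more bodies can, and von Zeipel \cite{vZ} showed that the system must then become unbounded. After an example with regularized binary collisions by Mather and McGehee \cite{MM}, non-collision singularities were constructed by Xia \cite{Xia} for five bodies, by Gerver \cite{G} for many bodies in the plane, and by Xue \cite{Xue} for four; see also \cite{GHX}, and \cite{Q} for a recent account. Whether they exist for non-zero curvature was asked by Diacu, P\'erez-Chavela and Santoprete \cite{DPS}, and again by Diacu \cite[Sec.\,3.2]{D}. He pointed to the absence of centre of mass integrals as a difficulty, and remarked that compactness appears to rule such singularities out on the sphere. To our knowledge, no example has been found on any space of non-zero constant curvature.

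Our principal result is that non-collision singularities do occur on the sphere, and that they occur, for suitable masses, precisely when $N\geq3$.

The mechanism is as follows. A tight binary and a light third body run in opposite directions around a great circle, with zero total angular momentum. Conservation of angular momentum forces the light body to pass the binary, on every turn, at a distance proportional to the size of the binary, so no aiming is needed. If the binary is in the right phase, it is slightly tighter after the encounter, and the energy released speeds up all three bodies. The times between encounters then decrease geometrically, and the bodies travel an infinite distance in finite time.

To turn this into a proof we use two ideas from the work of Garc\'ia-Naranjo and Montaldi \cite{GM} on relative equilibria of two bodies. The first is that the antipodal map exchanges attraction and repulsion. Halfway between two of the encounters just described, the light body nearly hits the point antipodal to the binary, where the equations are also singular. The antipodal map turns this event into an ordinary encounter with a repelling body, so that one calculation, containing a sign, covers both. The second idea is to regard the curvature $\kappa$ as a parameter, and to use the rotational symmetry, in place of a centre of mass frame, to reach equations that are regular at $\kappa=0$. For us $\kappa$ is the curvature measured in units of the distance of closest approach, and it tends to zero along the solution.

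We construct two families of solutions, in Sections~\ref{sec:shrinking} and~\ref{sec:growing} respectively.

\begin{description}
\item[Shrinking family:] Here $N=3$. The phase of the binary depends so sensitively on the initial conditions that it can be chosen afresh at every encounter. We use this freedom to shrink the binary while keeping it nearly circular, which prevents collisions. The resulting set of singular solutions has full Hausdorff dimension in its level set of energy and momentum.

\item[Growing family:] Here $N\geq4$, and the additional bodies are spectators. They exert a torque on the first three, which becomes more and more significant as the binary shrinks. We therefore work in the opposite direction of time, let the binary grow from an arbitrarily small size, and pass to a limit. The phase is now also used to steer the great circle away from the spectators. Since equal masses at antipodal points exert opposite forces, the spectators need not be light.
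\end{description}

We close the introduction with some further related work. Collisions on the sphere are studied in \cite{DPS,D,AB}, and continuation from the plane to curved surfaces in \cite{BGPR,S}. The first order effect of a distant encounter on a binary is a classical calculation in stellar dynamics \cite{H,HR}, of which Section~\ref{sec:flat} is a simple instance. Drawing energy from a binary and selecting its phase by a Cantor set construction are ideas common to the Euclidean examples, going back to \cite{MM}, and our use of curves tangent to an invariant cone follows \cite{XD,Xue}. No result of these papers is needed in the proofs.

\section{Singularities on the sphere}
\label{sec:results}

Consider masses $m_1,\dots,m_N>0$ at points $\xx_1,\dots,\xx_N$ of the unit sphere $S\subset\R^3$, no two of them equal or antipodal. The potential energy is $-\sum_{i<j}m_im_j\cot q_{ij}$, where $q_{ij}$ is the geodesic distance. Let $\Pi_\xx$ be the orthogonal projection onto $T_\xx S$ and put $f(w)=w/|w|^3$. The equations of motion are
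\begin{equation}\label{eq:motion}
\ddot\xx_i+|\dot\xx_i|^2\xx_i=\FF_i=\sum_{j\neq i}m_jF(\xx_i,\xx_j),\qquad F(\xx,\pp)=f(\Pi_\xx\pp).
\end{equation}
The energy and the angular momentum $\sum m_i\xx_i\times\dot\xx_i$ are conserved. By rescaling time we assume throughout that $m_1+m_2=1$. The symbol $\asymp$ means that the ratio of two quantities is bounded above and below by positive constants.

\begin{theorem}[Three bodies]\label{th:three}
There is an absolute constant $c_0>0$ with the following property. Let $N=3$, $m_3<c_0m_1m_2$ and $h\in\R$. Then \eqref{eq:motion} has a solution of energy $h$ and zero angular momentum, defined on a finite interval $[0,t^*)$, such that none of $\xx_1,\xx_2,\xx_3$ has a limit as $t\to t^*$, and
\begin{equation}\label{eq:rates}
q_{12}\asymp(t^*-t)^2,\qquad |\dot\xx_i|\asymp(t^*-t)^{-1}\quad(i=1,2,3).
\end{equation}
The initial conditions of such solutions form a set of full Hausdorff dimension in the 8-dimensional set of states of energy $h$ and zero angular momentum.
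\end{theorem}

\begin{theorem}[More bodies]\label{th:many}
Let $N\geq4$, $m_3<c_0m_1m_2$ and $h\in\R$. Suppose that, for some choice of signs $s_j=\pm1$,
\begin{equation}\label{eq:balance}
\Bigl|\sum_{j\geq4}s_jm_j\Bigr|<m_3^{28}.
\end{equation}
Then \eqref{eq:motion} has a solution of energy $h$, defined on a finite interval $[0,t^*)$ and satisfying \eqref{eq:rates}, such that $\xx_4,\dots,\xx_N$ have limits as $t\to t^*$ and none of $\xx_1,\xx_2,\xx_3$ does.
\end{theorem}

For each $N$ these conditions define a non-empty open set of masses. Condition \eqref{eq:balance} holds if the additional bodies are very light, and for $N\geq5$ it also allows them to be arbitrarily heavy. We have not tried to optimize the exponent. The number of bodies cannot be lowered, as the following elementary fact shows.

\begin{proposition}\label{prop:two}
For $N=2$ there are no non-collision singularities.
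\end{proposition}

\begin{proof}
Conservation of energy keeps $q=q_{12}$ away from $\pi$ and bounds $q^{1/2}|\dot\xx_i|$. Thus $q^{3/2}$ is Lipschitz and has a limit at a singularity. This limit is zero, as otherwise the solution would stay in a compact part of phase space. If $\JJ$ is the angular momentum, then
$$m_1\dot\xx_1+m_2\dot\xx_2=\JJ\times\xx_1+m_2(\xx_2\times\dot\xx_2)\times(\xx_2-\xx_1)$$
is bounded. So $m_1\xx_1+m_2\xx_2$ converges, and hence so do $\xx_1$ and $\xx_2$.
\end{proof}

\begin{remark}
By scaling, the theorems hold for every positive curvature. They also hold on spheres of higher dimension, in which $S$ is totally geodesic. We make no claim about three comparable masses, or about negative curvature.
\end{remark}

The rest of the paper proves the two theorems. We use the antipodal equivalence of \cite[Sec.\,2]{GM} in the following form, which is immediate from \eqref{eq:motion}.

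\begin{lemma}\label{lem:antipodal}
Replacing $\pp$ by $-\pp$ changes the signs of $F(\xx,\pp)$ and $\cot q$, and preserves $\sin q$, where $q$ is the distance from $\xx$ to $\pp$.
\end{lemma}

\paragraph{Parameters.} Put
$$\mu=m_1m_2,\qquad M=1+m_3,\qquad \sigma^2=\frac{m_3}{M\mu},\qquad \delta=m_3\sigma^3=M\mu\sigma^5.$$
Then $\sigma^2<c_0$ and $M^{-1}+\mu\sigma^2=1$. For $c_0$ small we also have $m_3^{5/2}\leq\delta\leq\min(\mu,\sigma^5)$.

\paragraph{The spectators.} For $N\geq4$ it is convenient to smooth the interaction between the first three bodies and the others. Fix a smooth function $\Xi$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. The \defn{modified system} is obtained by replacing $\cot q_{ij}$ in the potential by $\Xi(\delta^{-4}\sin q_{ij})\cot q_{ij}$ whenever $i\leq3<j$. We work with this system, and check in Section~\ref{sec:growing} that the solutions we select do not feel the modification.

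Let $\zeta$ denote the positions and velocities of the spectators, and $\EE(\xx)$ the acceleration they give to one of the first three bodies placed at $\xx$. Fix $\pp\in S$. If $\xx_j=s_j\pp$ for all $j\geq4$, then by Lemma~\ref{lem:antipodal} the spectators act as a single mass $\sum s_jm_j$ at $\pp$. By \eqref{eq:balance} this mass has modulus less than $\delta^{11}$, so $|\EE|$ is at most an absolute multiple of $\delta^{-8}\delta^{11}$. Moving the spectators slightly apart, we find a state $\zeta_0$ and a closed coordinate ball $\mathcal B$ around it, on which no two spectators are equal or antipodal and
\begin{equation}\label{eq:spectators}
\max_S|\EE|\leq\delta^2,\qquad |\xx_j-s_j\pp|\leq\tfrac14\delta^4\quad(j\geq4).
\end{equation}
For $N=3$ we put $\EE=0$ and omit $\zeta$.

\paragraph{Constants.} We first choose a small absolute constant $r>0$, and then $c_0$, so that $\sigma$ is as small as we please in terms of $r$. Next we fix the masses, $h$, $\zeta_0$ and $\mathcal B$. Finally, a length $\eps>0$ is taken sufficiently small in terms of all of these. The positive constants $C,c$, and those implied by $O(\cdot)$, are absolute and do not depend on $r$. The constants $K$, and those implied by $O_*(\cdot)$, may depend on all these data except $\eps$. All may change from line to line.

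\section{Curvature as a small parameter}
\label{sec:curvature}

The binary $m_1,m_2$ will have size close to $\eps$, and the third body, or its antipode, will pass it at a distance close to $\alpha=\eps/\sigma$. With $\alpha$ as unit of length, the sphere has curvature $\kappa=\alpha^2$ and a quarter of a great circle has length $\ell=\pi/(2\alpha)$. As in \cite{GM} we write
$$\Sk\tau=\alpha^{-1}\sin(\alpha\tau),\qquad \Ck\tau=\cos(\alpha\tau),$$
which reduce to $\tau$ and $1$ at $\kappa=0$. We also put $\rho=(1+\tau^2)^{-1/2}$, and note that $\rho\geq\alpha/2$ for $|\tau|\leq\ell$.

\subsection{Coordinates}

Let $\yy\in S$ be the direction of $m_1\xx_1+m_2\xx_2$, and let $\bxi=\Pi_\yy(\xx_2-\xx_1)$. Write $\D=\Pi_\yy\,\d/\d t$ for the covariant derivative along $\yy$. Put $\gamma_1=-m_2$, $\gamma_2=m_1$ and $\beta_i=(1-\gamma_i^2|\bxi|^2)^{1/2}$. Then for $i=1,2$,
\begin{equation}\label{eq:binary}
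\xx_i=\beta_i\yy+\gamma_i\bxi,\qquad
\dot\xx_i=\beta_i\dot\yy+\gamma_i\D\bxi+(\dot\beta_i-\gamma_i\,\bxi\cdot\dot\yy)\,\yy.
\end{equation}
In this section sums without limits run over $i=1,2$. We have $\sum m_i\gamma_i=0$ and $\sum m_i\gamma_i^2=\mu$.

Let $\nn$ be the direction of $\xx_3\times\dot\xx_3$, so that the third body is moving along the great circle $\nn^\perp$. Let $\uu$ be the direction of $\Pi_\nn\yy$ and put $\ee=\nn\times\uu$. This gives a frame $g=(\uu,\ee,\nn)\in\SO(3)\subset\R^9$. Define $b$, $\tau\in[-\ell,\ell]$ and a sign $s=\pm1$ by
\begin{equation}\label{eq:frame}
\yy=\beta\uu-\alpha b\,\nn,\qquad s\xx_3=\cos(\alpha\tau)\,\uu+\sin(\alpha\tau)\,\ee,\qquad \beta=(1-\kappa b^2)^{1/2}.
\end{equation}
A \defn{passage} is a piece of solution along which $\tau$ increases from $-\ell$ to $\ell$. It is attracting if $s=1$ and repelling if $s=-1$. The end of one passage is the beginning of the next, which has the opposite sign.

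We identify $T_\yy S$ with $\mathbb C$ by letting $1$ and $\ii$ correspond to $\ee$ and $\yy\times\ee=\beta\nn+\alpha b\,\uu$. Let $\JJ$ be the angular momentum of the first three bodies. Define $X,P,U\in\mathbb C$, $v>0$ and $\LL\in\R^3$ by
$$\bxi=\eps X,\quad \D\bxi=\eps^{-1/2}P,\quad \dot\yy=\eps^{-1/2}\mu\sigma U,\quad m_3|\dot\xx_3|=\eps^{-1/2}\mu\sigma v,\quad \JJ=\eps^{1/2}\mu\LL.$$
Given $s$, the variables $(X,P,U,g,\tau,b,v)$ are coordinates for the first three bodies.

We replace $(X,P)$ by the Keplerian elements $(a,z,\lambda)$: the semi-major axis, the eccentricity vector and the mean longitude. With $G=\Im(\bar XP)$,
$$\frac1a=\frac2{|X|}-|P|^2,\qquad z=-\ii GP-\frac X{|X|},\qquad G=\sqrt{a(1-|z|^2)}.$$
These are analytic coordinates near the anticlockwise circular orbits, on which $z=0$ and $X=ae^{\ii\lambda}$. Finally, let $\mathcal D$ be the set of states of total energy $h$ satisfying
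\begin{equation}\label{eq:domain}
|a-1|,\ |z|,\ |\LL|\leq3r,\qquad \zeta\in\mathcal B,\qquad |\tau|\leq\ell,
\end{equation}
for which $v$, $b$ and $-U$ differ from $1$ by less than $\frac12$.

\subsection{Equations of motion}

A prime denotes $\eps^{3/2}\,\d/\d t$. In this subsection, each estimate $O$ or $O_*$ of a function of the state is asserted also for its first derivatives in all variables other than $\tau$; estimates of $\lambda$-derivatives are not differentiated again. The derivative bounds hold because the remainders are Taylor remainders of explicit smooth functions, and the one unbounded quantity, $w$ below, satisfies $|\partial_bw|\leq C|w|$.

\begin{proposition}\label{prop:equations}
The variables $Y=(a,z,g,\LL,\zeta)$, $\lambda$ and $\tau$, subject only to \eqref{eq:domain}, are coordinates on $\mathcal D$ for each $s$. On $\mathcal D$ each of $v$, $b$, $-U$ and $\tau'$ differs from $1$ by at most $Cr$. The equations of motion take the form
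$$\frac{\d Y}{\d\tau}=\Phi(Y,\lambda,\tau),\qquad \frac{\d\lambda}{\d\tau}=\Omega(Y,\lambda,\tau),$$
where, writing $\Phi_a$ for the $a$-component of $\Phi$,
\begin{subequations}\label{eq:bounds}
\begin{align}
\Phi&=O(\sigma^3\rho^3)+O_*(\alpha),\label{eq:Phi}\\
\Phi_a&=O(\delta\rho^3+\sigma^2\kappa),\label{eq:Phia}\\
\Omega&=1/a+O(\sigma^3\rho)+O_*(\alpha),\label{eq:Omega}\\
\partial_\lambda\Phi,\ \partial_\lambda\Omega&=O(\delta\rho^3)+O_*(\kappa).\label{eq:dlambda}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}
\emph{The forces.} By \eqref{eq:frame}, $s\xx_3=\beta\Ck\tau\;\yy+\alpha w$, where $w\in T_\yy S$ is
$$w=\Sk\tau+\ii b\Ck\tau.$$
For $i=1,2$ put $w_i=w-\sigma\gamma_iX\Ck\tau$. Both $|w|$ and $|w_i|$ lie between $c/\rho$ and $C/\rho$. From \eqref{eq:binary}, $\xx_i\cdot s\xx_3=\Ck\tau+O(\kappa/\rho)$. Hence the component of $\Pi_{\xx_i}(s\xx_3)$ in $T_\yy S$ is $\alpha(w_i+O(\kappa/\rho))$. Its component along $\yy$ is smaller by a factor $O(\eps)$, because the vector is orthogonal to $\xx_i$. With Lemma~\ref{lem:antipodal} this gives
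\begin{equation}\label{eq:forces}
\begin{gathered}
\sin q_{i3}=\alpha|w_i|(1+O(\kappa)),\qquad
\cot q_{i3}=\frac s\alpha\Bigl(\frac{\Ck\tau}{|w_i|}+O(\kappa)\Bigr),\\
\Pi_\yy F(\xx_i,\xx_3)=\frac s{\alpha^2}\bigl(f(w_i)+O(\kappa)\bigr).
\end{gathered}
\end{equation}
We shall meet the sums
$$W=\sum\frac{m_i}{|w_i|}=O(\rho),\qquad Q=\sum m_i\,\frac{b-\sigma\gamma_i\Im X}{|w_i|^3}=O(\rho^3).$$
When these are expanded in powers of $\sigma$, the linear terms cancel, the quadratic terms are $O(\mu\sigma^2\rho^3)$ and the remainders are $O(\mu\sigma^3\rho^3)$. In particular, at fixed $b$,
\begin{equation}\label{eq:dipole}
\sigma^3\partial_\lambda W,\ \sigma^3\partial_\lambda Q=O(\delta\rho^3).
\end{equation}

\emph{Momentum and energy.} In \eqref{eq:binary} we have $\beta_i=1+O(\eps^2)$, and the coefficient of $\yy$ in $\dot\xx_i$ is $O(\eps^{1/2})$. So the angular momentum of the binary has component $\eps^{1/2}\mu G+O(\eps^{5/2})$ along $\yy$, and component $\yy\times\dot\yy+O(\eps^{3/2})$ in $T_\yy S$. Its energy is $\frac12|\dot\yy|^2-\mu/(2\eps a)+O(\eps)$. The angular momentum of the third body is $\eps^{-1/2}\mu\sigma v\,\nn$, and $\nn=\beta\,\yy\times\ee-\alpha b\,\yy$. Therefore, if $H$ is the energy of the first three bodies alone,
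\begin{equation}\label{eq:constraints}
\begin{aligned}
vb&=G-\LL\cdot\yy+O_*(\kappa),\\
U&=-v-\ii\alpha\,\Pi_\yy\LL+O_*(\kappa),\\
M^{-1}v^2+\mu\sigma^2|U|^2&=1/a+2sM\sigma^3W\Ck\tau+2\eps H/\mu+O_*(\kappa).
\end{aligned}
\end{equation}
On the energy level, $H$ equals $h$ minus a smooth function of $\xx_1,\xx_2,\xx_3,\zeta$. Thus $\eps H=O_*(\alpha)$ and $\partial_\lambda(\eps H)=O_*(\kappa)$.

As a system for $(v,b,U)$, \eqref{eq:constraints} is a $C^1$-small perturbation of $vb=G-\LL\cdot\uu$, $U=-v$, $v^2=1/a$. By the implicit function theorem it has a unique solution in the range allowed. This is within $Cr$ of $(1,1,-1)$, and by \eqref{eq:dipole} it satisfies
\begin{equation}\label{eq:vbU}
\begin{gathered}
v=a^{-1/2}+O(\sigma^3\rho)+O_*(\alpha),\qquad U=-v+O_*(\alpha),\\
\partial_\lambda(v,b,U)=O(\delta\rho^3)+O_*(\kappa).
\end{gathered}
\end{equation}

\emph{The frame.} Differentiating $\xx_3\times\dot\xx_3=|\dot\xx_3|\,\nn$ gives $|\dot\xx_3|\,\dot\nn=-(\FF_3\cdot\nn)\,\nn\times\xx_3$. Here
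$$\FF_3\cdot\nn=\sum\frac{m_i\,\xx_i\cdot\nn}{\sin^3q_{i3}}+\EE(\xx_3)\cdot\nn,\qquad \xx_i\cdot\nn=-\alpha\bigl(b-\sigma\gamma_i\Im X+O(\kappa)\bigr).$$
Since $|\dot\xx_3|=\eps^{-1/2}v/(M\sigma)$, we obtain
\begin{equation}\label{eq:nu}
\nn'=\nu\,\bigl(\cos(\alpha\tau)\,\ee-\sin(\alpha\tau)\,\uu\bigr),\qquad \nu=\frac{sM\sigma^3}v\,Q+O_*(\kappa).
\end{equation}
Now differentiate \eqref{eq:frame}, using $\yy'=\alpha\mu\sigma^2U$ and $|\xx_3'|=\alpha v/M$. This gives
\begin{equation}\label{eq:chi}
\uu'\cdot\ee=\alpha\chi,\qquad \tau'=\frac vM-\chi,\qquad\text{where}\quad \chi=\frac{\mu\sigma^2\Re U+b\nu\Ck\tau}\beta.
\end{equation}
The basis of $T_\yy S$ turns, relative to parallel transport, at the rate
$$\omega=\ee'\cdot(\yy\times\ee)=-\beta\nu\Ck\tau-\kappa b\chi.$$
By \eqref{eq:dipole} and \eqref{eq:vbU},
\begin{equation}\label{eq:framebounds}
\begin{gathered}
\nu,\ \omega=O(\sigma^3\rho^3)+O_*(\kappa),\qquad \tau'=v+O(\sigma^3\rho^3)+O_*(\alpha),\\
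\partial_\lambda(\nu,\omega,\chi,\tau')=O(\delta\rho^3)+O_*(\kappa).
\end{gathered}
\end{equation}

\emph{The binary.} Projecting \eqref{eq:motion} to $T_\yy S$ and using \eqref{eq:binary}, we find
$$\beta_i\D\dot\yy+\gamma_i\D^2\bxi=\Pi_\yy\FF_i-\gamma_i|\dot\xx_i|^2\bxi-(2\dot\beta_i-\gamma_i\,\bxi\cdot\dot\yy)\,\dot\yy=\Pi_\yy\FF_i+O(1).$$
As $\FF_i=O(\eps^{-2})$, eliminating $\D\dot\yy$ leaves $\D^2\bxi=\Pi_\yy(\FF_2-\FF_1)+O(1)$. The mutual attraction contributes $-f(\bxi)+O(1)$ to the right hand side, and the spectators contribute $O_*(\eps)$. Recalling \eqref{eq:forces} and $\eps^2=\sigma^2\kappa$, we get
$$X'=P-\ii\omega X,\qquad P'=-f(X)+T-\ii\omega P,$$
with $T=sm_3\sigma^2(f(w_2)-f(w_1))+O(\sigma^2\kappa)$. Expanding $f$ about $w$,
\begin{equation}\label{eq:tide}
T=\frac{s\delta}2\Ck\tau\,\Bigl(\frac X{|w|^3}+\frac{3w^2\bar X}{|w|^5}\Bigr)+O(\sigma\delta\rho^4+\sigma^2\kappa).
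\end{equation}
In terms of the elements,
\begin{equation}\label{eq:Gauss}
a'=2a^2\Re(\bar PT),\qquad z'=-\ii\omega z-\ii\Im(\bar XT)P-\ii GT,
\end{equation}
and $\lambda'=a^{-3/2}-\omega+(\partial\lambda/\partial P)\,T$.

Finally $\zeta'=O_*(\eps^{3/2})$, and
\begin{equation}\label{eq:torque}
\LL'=\frac\eps\mu\sum_{i=1}^3m_i\,\xx_i\times\EE(\xx_i)
\end{equation}
is $O_*(\alpha)$, with $\lambda$-derivative $O_*(\kappa)$. Dividing all these equations by $\tau'$ and using \eqref{eq:vbU}, \eqref{eq:framebounds} and \eqref{eq:tide} gives \eqref{eq:bounds}.
\end{proof}

\subsection{Flat case: $\kappa=0$}
\label{sec:flat}

To leading order, a passage is the flight of a body along a straight line past a circular binary in the plane. That is, for some phase $\phi$,
\begin{equation}\label{eq:flat}
\kappa=0,\quad a=b=v=\tau'=1,\quad w=\tau+\ii,\quad X=e^{\ii(\phi+\tau)},\quad P=\ii X.
\end{equation}
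Put $\Theta=\rho^2(\tau+\ii)^2e^{-2\ii(\phi+\tau)}$. The leading term of \eqref{eq:tide} becomes $\frac12s\delta\rho^3(1+3\Theta)X$. Its contributions to $a'$ and $z'$ in \eqref{eq:Gauss} are $s\delta A$ and $s\delta B$, where
$$A=3\rho^3\Im\Theta,\qquad B=-\frac\ii4\,\rho^3e^{\ii(\phi+\tau)}\,(2+9\Theta-3\bar\Theta).$$
Moreover $Q=-\partial_bW$ when $\kappa=0$. So the part of the quadratic term of $Q$ that depends on $\phi$ is $\mu\sigma^2R$, where
$$R=-\frac34\,\frac\partial{\partial b}\Big|_{b=1}\Re\frac{(\tau+\ii b)^2e^{-2\ii(\phi+\tau)}}{(\tau^2+b^2)^{5/2}}.$$
We write $Z(\phi)=\int_\R B\,\d\tau$.

\begin{lemma}\label{lem:flat}
There are absolute constants $A_0,R_0,c_1>0$ with the following properties.
\begin{enumerate}
\item $\int_\R A\,\d\tau=A_0\sin2\phi$ and $\int_\R R\,\d\tau=-R_0\cos2\phi$.
\item For every $z\in\mathbb C$ and either sign, there is an interval of length $3c_1<1$ on which
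$$\pm\sin2\phi\geq\tfrac12,\qquad \cos2\phi\geq\tfrac12,\qquad \Re\bigl(\bar zZ(\phi)\bigr)\leq-c_1|z|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $p,b>0$ we have
$$\int_\R\frac{(\tau+\ii b)^2e^{-\ii p\tau}}{(\tau^2+b^2)^{5/2}}\,\d\tau=-\frac{I(pb)}{b^2},\qquad
I(p)=2\int_1^\infty\frac{e^{-px}\,\d x}{(x+1)^2\sqrt{x^2-1}}.$$
To see this, scale to $b=1$, write the integrand as $e^{-\ii p\tau}(\tau-\ii)^{-2}(1+\tau^2)^{-1/2}$, and wrap the contour around the cut $\tau=-\ii x$, $x\geq1$. The function $I$ is positive and decreasing, so the first claim holds with $A_0=3I(2)$ and $R_0=\frac32\bigl(I(2)-\frac{\d I}{\d p}(2)\bigr)$. In the same way,
$$Z(\phi)=-\frac\ii4\Bigl(2e^{\ii\phi}\int_\R\rho^3e^{\ii\tau}\d\tau-9I(1)e^{-\ii\phi}+3I(3)e^{3\ii\phi}\Bigr).$$

For the second claim we may take $|z|=1$. The first two inequalities hold on $\pm[\pi/12,\pi/6]$. The trigonometric polynomial $\Re(\bar zZ)$ has a non-zero third harmonic, so its maximum modulus on this interval is positive. By compactness the maximum is bounded below uniformly in $z$. Since $Z$ is Lipschitz, $|\Re(\bar zZ)|\geq c_1$ on a subinterval of length $3c_1$, for a suitable $c_1$. If the sign is wrong, we translate the subinterval by $\pi$ and use $Z(\phi+\pi)=-Z(\phi)$.
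\end{proof}

\section{A single passage}
\label{sec:passage}

Consider a solution that starts in $\mathcal D$ at $\tau=-\ell$, with
\begin{equation}\label{eq:initial}
|a-1|\leq10\alpha,\qquad |z|,\ |\LL|\leq2r,\qquad |\zeta-\zeta_0|\leq2\eps^{1/4}.
\end{equation}
Values at $\tau=\pm\ell$ carry the subscript $\pm$. The \defn{phase} and the \defn{deflection} of the passage are
$$\phi=\lambda|_{\tau=0},\qquad \theta=\int_{|\tau|\leq\alpha^{-1/2}}\frac\nu{\tau'}\,\d\tau.$$
We also put $d=\frac\pi2\mu\sigma^2$ and $\oo=\cos d\;\uu-\sin d\;\ee$. As we now show, $\oo_-$ is the place where the encounter will occur.

\subsection{The passage map}

\begin{proposition}\label{prop:passage}
The solution stays in $\mathcal D$ until $\tau=\ell$, with $a=1+O(\delta)$ throughout. The passage takes a time between $c\sigma\eps^{1/2}$ and $C\sigma\eps^{1/2}$, and
\begin{equation}\label{eq:kicks}
\begin{aligned}
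a_+&=1+s\delta\bigl(A_0\sin2\phi+O(r)\bigr),&\qquad |\LL_+-\LL_-|&\leq C\sigma\delta,\\
|z_+|&=|z_-+s\delta Z(\phi)|+O(r\delta),& |\zeta_+-\zeta_-|&\leq K\eps^{1/2}.
\end{aligned}
\end{equation}
Moreover, the following hold up to errors $O_*(\alpha^{1/2})$:
\begin{enumerate}
\item $\nn=\nn_\pm$ for $\pm\tau\geq\alpha^{-1/2}$;
\item $\xx_1=\xx_2=s\xx_3=\oo_-$ for $|\tau|\leq\alpha^{-1/2}$;
\item $\nn_+=\cos\theta\;\nn_-+\sin\theta\;\nn_-\times\oo_-$, and the distance from $\oo_-$ to $\oo_+$ is $2d$.
\end{enumerate}
\end{proposition}

\begin{proof}
As long as the solution is in $\mathcal D$, the change in $a$ is $O(\delta)$ by \eqref{eq:Phia}, and that in $z$ is $O(\sigma^3)$ by \eqref{eq:framebounds}--\eqref{eq:Gauss}. The change in $\zeta$ is $O_*(\eps^{1/2})$. By \eqref{eq:torque} and \eqref{eq:spectators}, that in $\LL$ is at most $C\ell\eps\delta^2/\mu\leq C\sigma\delta$. So the solution cannot leave $\mathcal D$ before $\tau=\ell$. The duration follows from $\tau'=1+O(r)$.

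By \eqref{eq:Omega}, $\lambda=\phi+\tau+O(\sigma^3|\tau|)$. Hence $X$, $P$, their $\lambda$-derivatives, and $w$, $\Ck\tau$, $a$, $b$, $v$, $\tau'$ all agree with their values in \eqref{eq:flat} up to relative errors $O(r/\rho)$. Substituting these values into the leading term of $T$, or into the quadratic term of $\sigma^3Q$, changes it by $O(r\delta\rho^2)$. The dependence of $v,b,\tau'$ on $\lambda$ is controlled by \eqref{eq:vbU} and \eqref{eq:framebounds}. Thus, along the solution,
\begin{equation}\label{eq:along}
\begin{aligned}
\bigl(\Phi_a,\ \partial_\lambda\Phi_a,\ \Phi_z+\ii\omega z/\tau'\bigr)&=s\delta\,(A,\ \partial_\phi A,\ B)+O(r\delta\rho^2+\sigma^2\kappa),\\
\partial_\lambda(\nu/\tau')&=s\delta\,\partial_\phi R+O(r\delta\rho^2)+O_*(\kappa).
\end{aligned}
\end{equation}
Integrating $\Phi_a$ gives $a_+$. For $z$ we use the integrating factor $\exp(\ii\int\omega/\tau'\,\d\tau)$, which has modulus one and equals $1+O(\sigma^3)$. This proves \eqref{eq:kicks}.

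The integral of $|\nu|$ over $|\tau|\geq\alpha^{-1/2}$ is $O_*(\alpha)$, which gives 1. By \eqref{eq:chi}, the frame turns about $\nn$ at the rate
$$\alpha\chi/\tau'=-\alpha\mu\sigma^2+O(\alpha\rho^3)+O_*(\kappa)$$
per unit of $\tau$. Up to $O_*(\alpha^{1/2})$, it therefore turns through $-d$ about $\nn$ on each of the two outer intervals. On the inner interval, by \eqref{eq:nu}, it turns about $\uu$, carrying $\nn$ towards $\ee$ at the rate $\nu/\tau'$, with an error $O_*(\alpha)$ in the angular velocity. Claims 2 and 3 follow, using \eqref{eq:frame}.
\end{proof}

\begin{remark}\label{rmk:sizes}
Throughout a passage $q_{12}\asymp\eps$, and $\sin q_{13},\sin q_{23}\geq c\eps$. Also $|\dot\xx_i|\asymp\eps^{-1/2}$ for $i=1,2,3$, where for $i=1,2$ we use \eqref{eq:binary} and $|\gamma_i|\geq\mu$. At the start, $\xx_1,\xx_2$ are within $O(\alpha)$ of $\uu_-$ and $s\xx_3=-\ee_-$. So by claim 2, each of the three bodies moves to a distance at least $d/2$ from its starting point.
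\end{remark}

\subsection{Linearization}

Let $(\wh Y,\wh\lambda)$ be a solution of the linearized equations along the passage, and let $\wh a,\wh\phi,\wh\theta$ be the corresponding variations of $a,\phi,\theta$.

\begin{proposition}\label{prop:linear}
Suppose that $\wh a_-=-\alpha$, $0\leq\wh\lambda_-\leq2$ and $|\wh Y_-|\leq\alpha^{1/2}$. Then $1\leq\wh\phi\leq4$, $|\wh Y_+|\leq K$, and
\begin{gather*}
\wh a_+=s\delta\wh\phi\,\bigl(2A_0\cos2\phi+O(r)\bigr),\qquad
\wh\theta=s\delta\wh\phi\,\bigl(2R_0\sin2\phi+O(r)\bigr),\\
\wh\lambda_+=-\ell\,\bigl(\wh a_++O(r\delta)\bigr).
\end{gather*}
\end{proposition}

\begin{proof}
Write $\tau^+=\max(\tau,0)$. Let $\Lambda\geq1$ be an absolute constant, to be chosen below; we may assume $\Lambda\sigma^2\leq1$. We work on the largest interval starting at $-\ell$ on which
\begin{equation}\label{eq:bootstrap}
|\wh\lambda|\leq5(1+\Lambda\delta\tau^+).
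\end{equation}
The constants $C$ that follow do not depend on $\Lambda$.

By \eqref{eq:Phi} and \eqref{eq:dlambda},
$$|\d\wh Y/\d\tau|\leq(C\rho^3+K\alpha)|\wh Y|+(C\delta\rho^3+K\kappa)(1+\tau^+).$$
The Gronwall factor from $\tau_0$ to $\tau$ is at most $C+K\alpha(\tau-\tau_0)$, since $\alpha(\tau-\tau_0)\leq\pi$. Also
$$\int_{-\ell}^\tau(\tau-\tau_0)\,\rho(\tau_0)^3(1+\tau_0^+)\,\d\tau_0\leq C(1+\tau^+).$$
It follows that
\begin{equation}\label{eq:Yhat}
|\wh Y|\leq C\delta\rho^2+K\alpha^{1/2}\quad(\tau\leq0),\qquad |\wh Y|\leq C\delta+K\alpha\tau\quad(\tau\geq0).
\end{equation}
Next, \eqref{eq:Phia} gives $|\d\wh a/\d\tau|\leq C(\delta\rho^3+\sigma^2\kappa)(1+\Lambda\delta\tau^+)$. As $\kappa\ell^2=\pi^2/4$,
\begin{equation}\label{eq:ahat}
|\wh a+\alpha|\leq C\delta\rho^2+C\sigma^2\alpha\quad(\tau\leq0),\qquad |\wh a|\leq C\delta(1+\Lambda\sigma^2)\leq C\delta\quad(\tau\geq0).
\end{equation}
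From \eqref{eq:Omega}, \eqref{eq:dlambda} and \eqref{eq:Yhat},
\begin{equation}\label{eq:lambdahat}
\Bigl|\frac{\d\wh\lambda}{\d\tau}+\frac{\wh a}{a^2}\Bigr|\leq(C\rho+K\alpha)|\wh Y|+(C\delta\rho^3+K\kappa)|\wh\lambda|\leq
\begin{cases}C\delta\rho^3+K\alpha^{1/2}\rho&(\tau\leq0),\\ C\delta\rho+K\alpha&(\tau\geq0).\end{cases}
\end{equation}
Since $\alpha^{1/2}\log\ell\to0$, the last two estimates give
$$\wh\lambda=\wh\lambda_-+\alpha(\tau+\ell)+O(\sigma^2)\qquad(\tau\leq0).$$
They also give $|\d\wh\lambda/\d\tau|\leq C_1\delta$ for both signs of $\tau$, with $C_1\geq1$ independent of $\Lambda$. Take $\Lambda=C_1$. As $\alpha\ell=\pi/2$, we get $|\wh\lambda|\leq4+\Lambda\delta\tau^+$. This strictly improves \eqref{eq:bootstrap}, so all the estimates hold on $[-\ell,\ell]$. In particular $1\leq\wh\phi\leq4$ and $|\wh Y_+|\leq K$.

We now know that $|\wh\lambda-\wh\phi|+|\wh Y|\leq C\delta/\rho$. So by \eqref{eq:Phia} and \eqref{eq:along},
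$$\d\wh a/\d\tau=s\delta\wh\phi\,\partial_\phi A+O\bigl(r\delta(\rho^2+\alpha)\bigr).$$
By Lemma~\ref{lem:flat}, $\wh a=s\delta\wh\phi\,(2A_0\cos2\phi+O(r+\rho))$ for $\tau\geq0$. This gives $\wh a_+$, and integrating \eqref{eq:lambdahat} over $[0,\ell]$ gives $\wh\lambda_+$. Similarly, by \eqref{eq:framebounds} and \eqref{eq:along}, the variation of $\nu/\tau'$ is
$$s\delta\wh\phi\,\partial_\phi R+O(r\delta\rho^2)+O_*(\kappa/\rho).$$
Integrating this over $|\tau|\leq\alpha^{-1/2}$ gives $\wh\theta$.
\end{proof}

\subsection{Choosing the phase}

An \defn{$\eps$-curve} is a $C^1$ curve in $\mathcal D\cap\{\tau=-\ell\}$, parametrized by $a\in[1,1+10\alpha]$, such that
\begin{equation}\label{eq:cone}
|\d Y/\d a|\leq\alpha^{-1/2},\qquad -2\leq\alpha\,\d\lambda/\d a\leq0,
\end{equation}
and whose \defn{base point} $a=1$ satisfies
\begin{equation}\label{eq:base}
|z|\leq r,\qquad |\LL|\leq r,\qquad |\zeta-\zeta_0|\leq\eps^{1/4}.
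\end{equation}
Along such a curve $Y$ varies by at most $10\alpha^{1/2}$, so \eqref{eq:initial} holds. Proposition~\ref{prop:linear} applies to $-\alpha$ times the tangent vector.

\begin{lemma}\label{lem:step}
Let $\Gamma$ be an $\eps$-curve and let $\eta=\pm1$. If $\eta=-1$, assume that $N=3$ and $\LL=0$ on $\Gamma$. Then there is an arc $\Gamma^*\subset\Gamma$ with the following properties.
\begin{enumerate}
\item Along $\Gamma^*$, the phase $\phi$ sweeps an interval of length $c_1$, and the deflection $\theta$ sweeps one of length at least $c\delta$.
\item The passage maps each point of $\Gamma^*$ to the base point of an $\eps_1$-curve $\Gamma_1$ contained in the image of $\Gamma$, where $c\delta\leq\eta\,(\eps_1/\eps-1)\leq C\delta$.
\item On the preimage of $\Gamma_1$, the phase varies by at most $K\alpha$, and the derivative of the parameter of $\Gamma_1$ with respect to that of $\Gamma$ has modulus between $c\delta/\alpha$ and $C\delta/\alpha$.
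\end{enumerate}
\end{lemma}

\begin{proof}
Since $1\leq-\alpha\,\d\phi/\d a\leq4$, the phase moves monotonically along $\Gamma$ through an interval of length at least $10>2\pi+1$. Let $z_0$ be the value of $z$ at the base point. By Lemma~\ref{lem:flat}, there is an arc of $\phi$-length $3c_1$ on which
$$\eta s\sin2\phi\geq\tfrac12,\qquad \cos2\phi\geq\tfrac12,\qquad s\Re\bigl(\bar z_0Z(\phi)\bigr)\leq-c_1|z_0|.$$
Let $\Gamma^*$ be its middle third. As $r$ is small, Proposition~\ref{prop:linear} shows that on the whole arc $|\d a_+/\d\phi|$ and $|\d\theta/\d\phi|$ lie between $c\delta$ and $C\delta$, which proves 1. It also shows that
\begin{equation}\label{eq:newcone}
|\d Y_+/\d a_+|\leq K,\qquad \alpha\,\d\lambda_+/\d a_+=-\tfrac\pi2+O(r).
\end{equation}

Take a point of $\Gamma^*$, let $a_*$ be its value of $a_+$, and put $\eps_1=a_*\eps$. By \eqref{eq:kicks}, $c\delta\leq\eta(a_*-1)\leq C\delta$. Changing the scale from $\eps$ to $\eps_1$ divides $a$ by $a_*$ and $\LL$ by $a_*^{1/2}$. It leaves $z,\lambda,g,\zeta$ unchanged, and multiplies $v,b,U$ by factors $1+O(\delta)$. Let $\Gamma_1$ be the part of the image of the arc on which $1\leq a_+/a_*\leq1+10\eps_1/\sigma$. This whole range is attained, because $a_+$ covers $[a_*,a_*+c\delta]$. Claim 3 follows from the bounds on $\d a_+/\d\phi$, and \eqref{eq:cone} for $\Gamma_1$ follows from \eqref{eq:newcone}.

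It remains to check \eqref{eq:base}. We have
$$|z_0+s\delta Z(\phi)|^2\leq|z_0|^2-2c_1\delta|z_0|+C\delta^2\leq(r-\tfrac12c_1\delta)^2.$$
By convexity, the second inequality need only be checked at $|z_0|=0$ and $|z_0|=r$, where it holds because $\delta$ is small compared with $r$. Hence, by \eqref{eq:kicks},
$$|z_+|\leq r-\tfrac12c_1\delta+Cr\delta+10\alpha^{1/2}\leq r.$$
If $\eta=-1$, then $\LL$ remains zero and there is no $\zeta$. If $\eta=1$, then $a_*\geq1+c\delta$. The new value of $|\LL|$ is then at most $a_*^{-1/2}(r+10\alpha^{1/2}+C\sigma\delta)\leq r$, since $\sigma$ is small compared with $r$. Likewise $|\zeta_+-\zeta_0|\leq\eps^{1/4}+K\eps^{1/2}\leq\eps_1^{1/4}$.
\end{proof}

\section{Shrinking family}
\label{sec:shrinking}

Let $N=3$, so that the modified system is the original one. We use two standard facts about the Hausdorff measures $\mathcal H^p$, both found in \cite{Mat}. The first is the mass distribution principle: a compact subset of $\R$ has dimension $1$ if it carries a probability measure giving mass at most $x^{1-o(1)}$ to intervals of length $x\to0$. The second \cite[Theorem~7.7]{Mat} is that if $E\subset\R\times\R^k$ has slices $E_y\subset\R$, then $\int^*\mathcal H^p(E_y)\,\d y$ is at most a constant times $\mathcal H^{p+k}(E)$.

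\begin{proof}[Proof of Theorem~\ref{th:three}]
Fix a small $\eps_0$. For any constant values of $g$, $\lambda$ and $z$ with $|z|\leq r$, and with $\LL=0$, letting $a$ vary gives an $\eps_0$-curve $\Gamma_0$.

Apply Lemma~\ref{lem:step} with $\eta=-1$. By claims 1 and 3, every $\eps$-curve with $\LL=0$ contains at least $1/(K\alpha)$ disjoint closed arcs, each mapped onto a new curve of the same kind. Iterating, we obtain nested finite families of closed intervals $\Delta\subset\Gamma_0$. An interval of level $n$ is mapped by $n$ passages onto an $\eps_n$-curve. The scales depend on the interval, but always satisfy
\begin{equation}\label{eq:geometric}
1-C\delta\leq\eps_{k+1}/\eps_k\leq1-c\delta.
\end{equation}
Let $\mathcal C$ be the non-empty compact set of points that lie in an interval of every level.

A solution starting in $\mathcal C$ makes infinitely many passages, of durations $\asymp\eps_n^{1/2}$. By \eqref{eq:geometric} their sum $t^*$ is finite, and $t^*-t\asymp\eps_n^{1/2}$ during the passage of scale $\eps_n$. Remark~\ref{rmk:sizes} gives \eqref{eq:rates}. It also shows that each body is displaced by at least $d/2$ during every passage, so none of them has a limit.

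To compute the dimension, write $\alpha_k=\eps_k/\sigma$ and allow $K$ to depend on $\eps_0$. By claim 3 of Lemma~\ref{lem:step} and \eqref{eq:geometric}, an interval of level $n\geq1$ satisfies
$$K^{-n}\leq\frac{|\Delta|}{\alpha_0\cdots\alpha_{n-1}}\leq K^n,\qquad\text{and so}\qquad |\Delta|\leq K^ne^{-c\delta n^2}.$$
Define a probability measure on $\mathcal C$ by sharing the mass of each interval equally among its subintervals of the next level. The mass of $\Delta$ is at most $K^n\alpha_0\cdots\alpha_{n-1}$, and hence at most $K^{2n}|\Delta|$.

Given an interval of small length $x$, cover its intersection with $\mathcal C$ by the maximal intervals $\Delta$ of length at most $x$ that meet it. These are disjoint and have total length at most $3x$. Their parents are longer than $x$, so their levels satisfy $n\leq K\sqrt{\log(1/x)}$. The given interval therefore has mass at most $x^{1-o(1)}$, and $\mathcal C$ has dimension $1$.

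Finally, use $a$, the six parameters $(g,\lambda,z)$ and the time along the flow as local coordinates on the set of states of energy $h$ and zero angular momentum. For an open set of values of the last seven coordinates, the initial conditions we have found meet the $a$-line in a set of dimension $1$. By the slicing inequality they form a set of dimension $8$.
\end{proof}

\section{Growing family}
\label{sec:growing}

Now let $N\geq4$. We must keep the first three bodies away from the points $\pm\pp$ where the spectators are gathered. Call an $\eps$-curve \defn{safe} if its base point satisfies
$$|\nn\cdot\pp|\geq\delta^4,\qquad |\oo\times\pp|\geq\delta^2.$$

\begin{lemma}\label{lem:safe}
Let $\Gamma$ be safe. In Lemma~\ref{lem:step} with $\eta=1$, the point of $\Gamma^*$ can be chosen so that $\Gamma_1$ is safe. Every passage from $\Gamma$ to $\Gamma_1$ is then a solution of the original equations \eqref{eq:motion}.
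\end{lemma}

We first deduce the theorem, and prove the lemma at the end of the section.

\begin{proof}[Proof of Theorem~\ref{th:many}]
Fix $\bar\eps$ so small that Lemma~\ref{lem:safe} and the preceding results hold for $\eps\leq2\bar\eps$, and let $\eps_0<\bar\eps$. Take the $\eps_0$-curve on which $z=0$, $\lambda=0$, $\LL=0$, $\zeta=\zeta_0$, and $g$ is a fixed frame with $\nn=\pp$. It is safe. Repeated use of Lemma~\ref{lem:safe} gives safe curves whose scales satisfy
$$1+c\delta\leq\eps_{k+1}/\eps_k\leq1+C\delta.$$
We stop at the first scale exceeding $\bar\eps$. Each curve lies in the image of the one before. Following a point of the last curve backwards, we thus obtain a solution of \eqref{eq:motion} of energy $h$ that passes through all of them. Let it start on the first curve at $t=0$. It is defined at least up to a time $t_0=c\sigma\bar\eps^{1/2}$ independent of $\eps_0$.

Put $\bar t=t+\eps_0^{1/2}$. Summing the durations shows that $\bar t\asymp\eps_k^{1/2}$ during the passage of scale $\eps_k$. By Remark~\ref{rmk:sizes}, \eqref{eq:base} and the bound \eqref{eq:clear} below, we have on $[0,t_0]$
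\begin{equation}\label{eq:uniform}
q_{12}\asymp\bar t^{\,2},\qquad |\dot\xx_i|\asymp\bar t^{\,-1}\ \ (i\leq3),\qquad \min_{i<j}\sin q_{ij}\geq\bar t^{\,2}/K,\qquad |\zeta-\zeta_0|\leq K\bar t^{\,1/2}.
\end{equation}
There is also a constant $K_0$ such that, for $\eps_0^{1/2}\leq t\leq t_0/K_0$, the interval $[t,K_0t]$ contains a whole passage. For such $t$,
\begin{equation}\label{eq:diameter}
\operatorname{diam}\,\xx_i([t,K_0t])\geq d/2\qquad(i=1,2,3).
\end{equation}
None of these constants depends on $\eps_0$.

Now let $\eps_0\to0$. By \eqref{eq:uniform}, on each interval $[t_1,t_0]$ with $t_1>0$ the solutions stay in a fixed compact subset of phase space. A subsequence therefore converges, locally uniformly on $(0,t_0]$, to a solution of \eqref{eq:motion} of energy $h$. The limit satisfies \eqref{eq:uniform} with $\bar t=t$, and \eqref{eq:diameter} for all small $t>0$. So as $t\to0$ the spectators converge, while none of the first three bodies does. Reversing time gives the required solution, with $t^*=t_0$.
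\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:safe}]
Let $\nn$ and $\oo$ refer to the base point of $\Gamma$. The vectors $\nn$ and $\nn\times\oo$ form an orthonormal basis of $\oo^\perp$. So by Proposition~\ref{prop:passage} there is a constant $\theta_0$ such that, along $\Gamma$,
$$\nn_+\cdot\pp=|\oo\times\pp|\,\sin(\theta-\theta_0)+O_*(\alpha^{1/2}).$$
Since $\theta$ sweeps an interval of length $c\delta$ along $\Gamma^*$, we can choose the point so that
$$|\nn_+\cdot\pp|\geq c\delta\,|\oo\times\pp|\geq c\delta^3\geq\delta^4.$$

For the second condition, note that $d\geq\delta/\sigma^3$. If $|\oo\times\pp|\geq d/2$, then, as $\oo_+$ is orthogonal to $\nn_+$,
$$|\oo_+\times\pp|\geq|\nn_+\cdot\pp|\geq\tfrac12c\delta d\geq\delta^2.$$
Otherwise $\oo$ is within distance $d$ of one of $\pm\pp$. Up to $O_*(\alpha^{1/2})$, the distance from $\oo$ to $\oo_+$ is $2d$, so the distance from $\oo_+$ to that point is between $d$ and $3d$. Hence $|\oo_+\times\pp|\geq d/2\geq\delta^2$. In both cases $\Gamma_1$ is safe.

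Now consider any passage from $\Gamma$ to $\Gamma_1$, and apply claims 1 and 2 of Proposition~\ref{prop:passage}. For $|\tau|\leq\alpha^{-1/2}$, the first three bodies are within $O_*(\alpha^{1/2})$ of $\pm\oo$. Before and after this, they are within $O_*(\alpha^{1/2})$ of the great circle $\nn^\perp$ of the base point of $\Gamma$ and of $\Gamma_1$ respectively. As both curves are safe, $|\xx_i\times\pp|\geq\delta^4-K\alpha^{1/2}$ throughout. By \eqref{eq:spectators},
\begin{equation}\label{eq:clear}
\sin q_{ij}>\tfrac12\delta^4\qquad(i\leq3<j),
\end{equation}
and in this region the modified system coincides with \eqref{eq:motion}.
\end{proof}

\end{document}
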